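\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rems}[thm]{Remarks}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\MN}{\mathfrak{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}

\title[Morphisms between moduli stacks of curves]{Morphisms between moduli stacks of curves in positive characteristic}
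\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The moduli stack $\M_{g,n}$ over an algebraically closed field of characteristic $p>0$ admits two evident kinds of morphisms to stacks of the same series: the forgetful maps and the powers of Frobenius. We prove that for $g\ge6$ and $h\le(g-1)2^{g-2}(2^{g-1}-1)$ every non-constant morphism $\M_{g,n}\to\M_{h,m}$ is a composition of these. There is no restriction on $p$, $n$, or $m$, and for odd $p$ the bound is optimal up to a factor less than $9$. We obtain the same result with smaller bounds for $g=3,4,5$, and with no bound on $h$ for semistable morphisms when $g\ge4$. The semistable principally polarized abelian schemes over $\M_{g,n}$ are also described.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. For $2g-2+n>0$, the stack $\M_{g,n}$ over $k$ classifies smooth projective curves of genus $g$ with $n$ distinct ordered points. A morphism $F\colon\M_{g,n}\to\M_{h,m}$ is a rule which produces one smooth pointed curve from another, algebraically and without exceptions. Our aim is to find all such rules for a wide range of $h$. We begin with some notation.

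Throughout, $g\ge3$, $n\ge0$, $\M=\M_{g,n}$, and $\ell\ne p$ is a prime. Morphisms of stacks are defined over $k$ and considered up to isomorphism. A morphism is \emph{constant} if its image is a point. In the stack $\Mb$ of stable curves, $\Delta_0$ is the divisor of curves with a nonseparating node, and $\Delta_1$ is that of curves with an unmarked tail of genus one. We let $\Gamma$ be the pure mapping class group of type $(g,n)$, and $T_a\in\Gamma$ the Dehn twist about a simple closed curve $a$.

An injection $\iota\colon\{1,\dots,m\}\to\{1,\dots,n\}$ defines the \emph{forgetful map}
\[
\pi_\iota\colon\M_{g,n}\to\M_{g,m},\qquad (X;x_1,\dots,x_n)\mapsto(X;x_{\iota(1)},\dots,x_{\iota(m)}).
\]
The \emph{Frobenius morphism} $\Fr\colon\M_{g,m}\to\M_{g,m}$ sends a family $X/S$ to its pullback $X^{(p)}/S$ under the absolute Frobenius of $S$. An abelian scheme over $\M$ is called \emph{semistable} if it has semi-abelian reduction at the generic point of $\Delta_0$. A family of curves over $\M$, or the corresponding morphism $F$, is semistable if its Jacobian is. Put
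\[
\beta(3)=3,\quad\beta(4)=11,\quad\beta(5)=150,\quad
\beta(g)=(g-1)\,2^{g-2}(2^{g-1}-1)\ \text{ for } g\ge6 .
\]
The main results are the following two theorems; see also Theorem \ref{thm:ab} on abelian schemes.

\begin{thm}\label{thm:1}
Let $g\ge3$ and $h\le\beta(g)$. Then every non-constant morphism $F\colon\M_{g,n}\to\M_{h,m}$ is of the form
\begin{equation}\label{eq:form}
F=\Fr^a\circ\,\pi_\iota,\qquad a\ge0 .
\end{equation}
In particular, $h=g$ and $m\le n$.
\end{thm}

\begin{thm}\label{thm:2}
Let $g\ge4$. Then every non-constant semistable morphism $\M_{g,n}\to\M_{h,m}$ is of the form \eqref{eq:form}, whatever $h$ is.
\end{thm}

Thus for $g\ge3$ the non-constant endomorphisms of $\M_{g,n}$ are generated by $\Fr$ and the permutations of the marked points.

Let us recall what is known over $\mathbb C$. Royden's theorem on Teichm\"uller space \cite{Ro} determines the automorphisms of $\M_g$. Antonakoudis, Aramayona, and Souto \cite{AAS} treated arbitrary holomorphic maps for $g\ge6$ and $h\le2g-2$. The best range known to us is the following.

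\smallskip
\noindent\textbf{De Pool--Souto Theorem} (\cite{DS}). \emph{Over $\mathbb C$, for $g\ge4$ and $h\le3\cdot2^{g-3}$, every non-constant holomorphic map $\M_{g,n}\to\M_{h,m}$ is forgetful.}
\smallskip

For maps to the moduli space of principally polarized abelian varieties of dimension $h$, Farb \cite{Fa1} proved that the Torelli map is the only non-constant one with $h\le g$. Morris \cite{Mo} classified the maps with $h\le2g-1$.

In his survey of these problems Farb proposed to explore them over arbitrary fields \cite[\S1]{Fa2}. The question is raised again by Cheng \cite[\S1.5.2]{Ch}, who proved the infinitesimal rigidity of the Torelli morphism in characteristic $p$. Other results in characteristic $p$ concern the automorphisms of $\Mb_{g,n}$ \cite{FM} and the sections of the universal curve \cite{Wa}. As far as we know, even the endomorphisms of $\M_g$ had not been determined.

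\begin{rems}
(a) Theorem \ref{thm:1} needs a bound on $h$. Let $p$ be odd and $n\ge1$. Embed $X$ in $\Jac X$ by means of $x_1$, and take its preimage under multiplication by $2$. This gives a non-constant morphism $\M_{g,n}\to\M_h$ with $h=(g-1)4^g+1$, which is less than $9\beta(g)$ for $g\ge6$. McMullen asked whether over $\mathbb C$ all maps come from such covering constructions \cite[Question 4.5]{Fa2}. We do not settle the analog of this question for non-semistable morphisms with $h>\beta(g)$. However, for $g\ge10$ our range includes the range $h<4^g-1$ singled out in loc.\ cit.

(b) The assumption $g\ge3$ is needed as well. The coarse space of $\M_2$ is affine, so it carries a non-constant function $f$. For $p=2$ the equation $y^2+y=x^5+fx^3$ defines a non-constant endomorphism of $\M_2$ with one-dimensional image.

(c) The proofs over $\mathbb C$ start from the homomorphism of mapping class groups induced by $F$. In characteristic $p$ there is no such homomorphism. Moreover, the monodromy of $F$ could a priori be wildly ramified, and a family of abelian varieties with trivial monodromy need not be constant.
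\end{rems}

The paper is organized as follows. In Section \ref{sec:tame} we show that all finite \'etale covers of $\M$ are tame, so that $\Gamma$ acts on any $\ell$-adic local system on $\M$. In Section \ref{sec:ab} we describe the semistable abelian schemes over $\M$ by means of lattices whose determinant is a power of $p$. In Section \ref{sec:deg} we prove that any family of curves of genus $h\le\beta(g)$ over $\M$ is semistable. The tool there is the nefness of the cotangent lines at the nodes of the degenerate fibers. Theorems \ref{thm:1} and \ref{thm:2} are deduced in Section \ref{sec:end}.

Lemma \ref{lem:crit} is in the spirit of Kindler's comparison of regular singularities with tameness \cite{Ki}. Lemma \ref{lem:rep} uses braid relations much as in \cite{Ko}. The strategy of eliminating the finite order part of a Dehn twist by letting the group of a large subsurface act on a small finite set comes from the topological setting, cf.\ \cite{AS}.

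\section{The fundamental group of $\M_{g,n}$}\label{sec:tame}

In this section $k'$ is an algebraically closed field of characteristic $p$. The letters $X$ and $E$ stand for smooth connected projective curves over $k'$, where $X$ has genus at least $2$.

\subsection{Complete curves in configuration spaces}
We use the following case of \cite[Theorem 0.2]{Ke}.

\smallskip
\noindent\textbf{Keel's Theorem.} \emph{Let $L$ be a nef and big line bundle on a projective surface over $k'$. If $L$ is semiample on the reduced union of all curves of $L$-degree zero, then $L$ is semiample.}

\begin{lem}\label{lem:conf}
Given distinct points $c_1,\dots,c_r\in X$, there exist a curve $E$, a point $e\in E$, and non-constant morphisms $x_i\colon E\to X$ with pairwise disjoint graphs such that $x_i(e)=c_i$.
\end{lem}

\begin{proof}
For $r=1$ take $E=X$. Suppose that $x_1,\dots,x_r$ are constructed, with graphs $G_i\subset E\times X$. Let $L=\mathrm{pr}_2^*\omega_X(\sum G_i)$. By adjunction $L$ is trivial on each $G_i$. Any other irreducible curve either dominates $X$, or is of the form $E\times\{c\}$ and meets $G_1$. In both cases its $L$-degree is positive. Furthermore, $L^2=L\cdot\mathrm{pr}_2^*\omega_X>0$.

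By Keel's Theorem a power of $L$ defines a birational morphism with connected fibers which contracts exactly the $G_i$. Hence through the point $(e,c_{r+1})$ there passes an irreducible curve disjoint from all the $G_i$. It dominates both factors, since every fiber of either projection meets $G_1$. Its normalization is the new curve $E$.
\end{proof}

\begin{lem}\label{lem:coord}
Let $x\colon E\to X$ be non-constant. Let $I$ be the ideal of the graph of $x$ in the completion of $\OO_{E\times X}$ along this graph, and let $\Psi=I/I^2=x^*\omega_X$. Fix $e\in E$ and a formal coordinate $z$ on $X$ at $x(e)$. If $\deg\Psi\ge2g(E)$, then $I\to\Psi$ has an $\OO_E$-linear section whose image at $e$ is spanned by $z$.
\end{lem}

\begin{proof}
The obstruction to lifting such a section from $I/I^{j+1}$ to $I/I^{j+2}$ lies in $H^1(E,\Psi^j(-e))$. This group vanishes for all $j\ge1$.
\end{proof}

The inequality $\deg\Psi\ge2g(E)$ can always be achieved by a purely inseparable base change, which increases $\deg\Psi$ and preserves the genus.

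\subsection{A criterion of tameness}
Let $\Theta$ be a line bundle on $E$. For an affine open set $U=\operatorname{Spec}R$ over which $\Theta$ has a generator $t$, we identify $\prod_{j\ge0}H^0(U,\Theta^j)$ with $R[[t]]$.

\begin{lem}\label{lem:crit}
Suppose that for each such $U$ we are given a finitely generated projective $R[[t]]$-module $B_U$ and a structure of finite \'etale $R((t))$-algebra on $A_U=B_U[1/t]$. Suppose that these data are compatible with base change to smaller open sets. If $\deg\Theta>0$, then the fiber of $A_U$ at any closed point $e\in U$ is a product of tame extensions of $k'((t))$.
\end{lem}

\begin{proof}
The substitution $t\mapsto t(1+\varepsilon)$ defines an $R$-algebra homomorphism $R((t))\to R((t))[[\varepsilon]]$, which does not depend on the choice of the generator $t$. By \'etaleness it has a unique extension
\[
\sigma=\sum_{i\ge0}\theta_i\varepsilon^i\colon A_U\to A_U[[\varepsilon]],\qquad\theta_0=\mathrm{id}.
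\]
We have $\theta_j(fb)=\sum_i\theta_i(f)\theta_{j-i}(b)$, and each $\theta_i$ preserves $R[[t]]$. Hence there is a least integer $a_j\ge0$ such that $\theta_i(B_U)\subset t^{-a_j}B_U$ for all $i\le j$ and all $U$.

The modules $B_U/tB_U$ glue to a vector bundle $\mathcal B$ on $E$. If $a_j>a_{j-1}$, then by the Leibniz rule $\theta_j$ is $R[[t]]$-linear modulo $t^{1-a_j}B_U$. So it induces a nonzero homomorphism $\mathcal B\to\mathcal B\otimes\Theta^{-a_j}$. For large $a_j$ there is no such homomorphism. Thus the sequence $(a_j)$ is bounded.

Now pass to the fiber at $e$. The map $\sigma$ fixes the idempotents, so it restricts to each factor $k'((s))$. Any two lattices being commensurable, there is a constant $c$ with $\sigma(k'[[s]])\subset s^{-c}k'[[s,\varepsilon]]$. Applying this to all powers of an element, we see that $c=0$ will do.

Write $t=us^d$, where $u$ is a unit. Then $\sigma(u)$ is a unit, and $\sigma(u)\sigma(s)^d=us^d(1+\varepsilon)$. Hence $s$ divides $\sigma(s)$. It follows that the derivation $\theta_1$ sends $k'[[s]]$ into $(s)$. Reducing the identity
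\[
1=\frac{\theta_1(t)}{t}=\frac{\theta_1(u)}{u}+d\,\frac{\theta_1(s)}{s}
\]
modulo $s$, we find that $p\nmid d$.
\end{proof}

\subsection{Covers of $\M_{g,n}$}
Recall the plumbing construction (cf.\ \cite[\S2]{IN}). Consider a stable pointed curve over a ring $R$ obtained from a smooth, possibly disconnected, curve $\widetilde X$ by identifying two sections $c',c''$. Choose formal coordinates $z,w$ along these sections. Gluing the constant deformation of $\widetilde X\setminus(c'\cup c'')$ to $R[[z,w]]$, with $t=zw$, gives a stable pointed curve over $R[[t]]$ which is smooth over $R((t))$. The construction commutes with base change and with the rescalings $(z,w,t)\mapsto(az,bw,abt)$, where $a,b\in R^\times$.

\begin{thm}\label{thm:tame}
Every finite \'etale cover $f\colon\M'\to\M$ is tamely ramified along the boundary of $\Mb$.
\end{thm}

\begin{proof}
Let $D$ be a boundary divisor in an \'etale chart of $\Mb$. Let $\kappa$ and $k'$ be the separable and the algebraic closure of $k(D)$. Apply plumbing to the one-nodal curve over $\kappa$, with any coordinates $z,w$. Then $\kappa[[t]]$ is an extension of the local ring of $D$ with ramification index one and with separable residue extension. The fields $\kappa((t))$ and $k'((t))$ have the same absolute Galois group. So it suffices to show that the pullback of $f$ to $k'((t))$ is tame.

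Since $g\ge3$, the curve $\widetilde X_{k'}$ has a component $X$ of genus at least $2$. Apply Lemma \ref{lem:conf} to all special points of $X$, and keep the other component, if any, constant. We get a family of one-nodal stable curves over $E$ whose fiber at $e$ is the given curve. The product $\Theta=\Psi'\otimes\Psi''$ of the cotangent lines at the two branches of the node has positive degree.

After a purely inseparable base change, Lemma \ref{lem:coord} attaches formal coordinates to the local generators of $\Psi'$ and $\Psi''$, extending $z$ and $w$. Plumbing now gives compatible morphisms $\operatorname{Spec}R[[t]]\to\Mb$ for the open sets $U=\operatorname{Spec}R$ over which $\Theta$ is trivial. Their fiber at $e$ is the original morphism from $\operatorname{Spec}k'[[t]]$.

Extend $f_*\OO_{\M'}$ to a coherent sheaf on $\Mb$, and let $B_U$ be the double dual of its pullback. This module is projective, because $R[[t]]$ is regular of dimension two. Lemma \ref{lem:crit} completes the proof.
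\end{proof}

\begin{nota}\label{not:root}
For $N$ prime to $p$, let $\MN=\MN_N$ be the $N$th root stack of $\Mb$ along the boundary \cite[Theorem 4.1]{MO}. It is a smooth proper Deligne--Mumford stack. Locally one adjoins to the smoothing parameter $t_\nu$ of each node $\nu$ a root $s_\nu$, with $s_\nu^N=t_\nu$, and takes the stack quotient by a copy $\mu(\nu)$ of $\mu_N$. Thus $\prod_\nu\mu(\nu)$ is a group of automorphisms of the corresponding point of $\MN$.
\end{nota}

For a smooth proper Deligne--Mumford stack over the Witt ring $W(k)$ with geometrically connected fibers, the specialization map of geometric fundamental groups is surjective. This is \cite[X]{SGA1}, combined with the existence theorem for stacks \cite{Ol}.

\begin{cor}\label{cor:pi}
There is a homomorphism $\Gamma\to\pi_1(\M)$ with dense image. It sends the twists about the components of a multicurve to generators of the inertia groups of the corresponding branches at a boundary point.
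\end{cor}

\begin{proof}
By Theorem \ref{thm:tame}, Abhyankar's lemma, and purity, $\pi_1(\M)=\varprojlim\pi_1(\MN_N)$. The stacks $\MN_N$ and their local coordinates lift to $W(k)$. Over $\mathbb C$ the orbifold fundamental group of $\M$ is $\Gamma$, and the loops around the boundary branches are Dehn twists. It remains to specialize.
\end{proof}

\begin{cor}\label{cor:mon}
Let $A$ be an abelian scheme over $\M$. There is an $N$ prime to $p$ such that all $T_a^N$ act unipotently on the rational Tate module $V_\ell A$. The operators $\p_a=(T_a^N-1)/N$ satisfy
\begin{equation}\label{eq:nil}
\p_a\p_b=0\quad\text{whenever $a$ and $b$ are disjoint or equal.}
\end{equation}
The scheme $A$ is semistable if and only if the nonseparating twists act unipotently.
\end{cor}

\begin{proof}
By Grothendieck's theorems \cite[IX]{SGA7}, inertia acts quasi-unipotently, its unipotent elements $u$ satisfy $(u-1)^2=0$, and unipotence of the inertia is equivalent to semi-abelian reduction. Our inertia groups have order prime to $p$. This gives everything except \eqref{eq:nil} for $a\ne b$. For the latter, apply the identity $(u-1)^2=0$ to $u=T_a^NT_b^N$, which is the monodromy along the arc $t_a=t_b=s^N$.
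\end{proof}

\section{Abelian schemes over $\M_{g,n}$}\label{sec:ab}

\subsection{Representations with square zero twists}
Let $S$ be a compact connected oriented surface of genus at least $2$, possibly with boundary and marked points. Let $H$ be the first homology, with coefficients in $\Q_\ell$, of the closed surface obtained by capping the boundary.

\begin{lem}\label{lem:rep}
Let $V$ be a nontrivial irreducible $\Q_\ell$-representation of the pure mapping class group of $S$. If the operators $\p_a=T_a-1$, for nonseparating $a$, satisfy \eqref{eq:nil}, then $V\cong H$.
\end{lem}

\begin{proof}
The group is generated by the twists about nonseparating curves $c_1,\dots,c_r$ which pairwise meet at most once and whose intersection graph is a tree \cite[\S4.4]{FMa}. Write $\p_i=\p_{c_i}$. For adjacent $i,j$ the braid relation reads
\[
\p_i+\p_i\p_j\p_i=\p_j+\p_j\p_i\p_j .
\]
No vertex is adjacent to both $i$ and $j$. So by \eqref{eq:nil} every $\p_l$ kills the image of this operator. Since $V$ has no nonzero invariant vectors, $\p_i\p_j\p_i=-\p_i$.

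Take the vertex $1$ as the root, choose a nonzero $v_1\in\p_1V$, and put $v_j=\p_jv_i$ whenever $j$ is a child of $i$. Then $v_j\in\p_jV$ for all $j$, and
\begin{equation}\label{eq:tree}
\p_jv_i=v_j,\quad\p_iv_j=-v_i\ \text{ if $j$ is a child of $i$},\qquad
\p_iv_j=0\ \text{ if $i,j$ are not adjacent.}
\end{equation}
Hence the $v_i$ are nonzero and span $V$.

Define operators $\p_i$ on $\Q_\ell^r$ by the formulas \eqref{eq:tree}, and consider the surjection $\Q_\ell^r\to V$. Its kernel is contained in $\bigcap\ker\p_i$ because all $v_i\ne0$. It contains $\bigcap\ker\p_i$ because $V$ has no invariants. So $V$ is determined by the tree. Since $H$ satisfies the same assumptions, $V\cong H$.
\end{proof}

\subsection{The generic Jacobian}
A general curve of genus $g\ge3$ has no nontrivial automorphism \cite{Po}, so a dense open substack of $\M$ is a variety. Let $K$ be its function field, $C/K$ the generic curve, and $J=\Jac C$. We let $\phi^a\colon J\to J^{(p^a)}$ denote the relative Frobenius.

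The Galois group of $K$ acts on $J[\ell]$ through the full group $\Sp_{2g}(\F_\ell)$ for every $\ell\ne p$ \cite{DM}. In particular, $\End_KJ=\Z$. By Ekedahl's theorem \cite{Ek}, $J$ is ordinary, and the Galois group acts on the $p$-adic Tate module $T_p$ of $J(\bar K)$ through the full group $\mathrm{GL}_g(\Z_p)$. Hence $J[\ell]$, $J[p]/\ker\phi$, and the Cartier dual $\ker\phi$ of the latter are simple group schemes over $K$. None of them has prime order.

\begin{lem}\label{lem:split}
$J[p]$ has no nonzero \'etale subgroup scheme over $K$.
\end{lem}

\begin{proof}
Such a subgroup $G$ would be a complement to $\ker\phi$. Then $J\cong(J/G)^{(p)}$, so the Kodaira--Spencer map of $J$ would vanish. However, over $\M_g$ this map is dual to the multiplication $\operatorname{Sym}^2H^0(\omega_C)\to H^0(\omega_C^2)$, which is nonzero, and $\M\to\M_g$ is smooth.
\end{proof}

\begin{defi}\label{def:JL}
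Let $\Lambda$ be a positive definite integral lattice whose determinant is a power of $p$; we allow $\Lambda=0$. Choose a basis $e_1,\dots,e_r$ such that the $p^{-a_i}e_i$ form a basis of the dual lattice. The form on $\Lambda$ and the principal polarization of $J$ define a polarization of $J\otimes\Lambda\cong J^r$, with kernel $\prod J[p^{a_i}]$. The identity component of this kernel is $\prod\ker\phi^{a_i}$. It is isotropic, being connected with \'etale dual. So the polarization descends to a principal polarization of the quotient
\[
J_\Lambda=J^{(p^{a_1})}\times\dots\times J^{(p^{a_r})} .
\]
\end{defi}

In rank one we get the Jacobians of the curves $C^{(p^a)}$. Homomorphisms of abelian schemes over a normal base extend from the generic point \cite[I.2.7]{FC}. Hence $J_\Lambda$ is the pullback of a principally polarized abelian scheme over $\M_g$.

\subsection{The structure of semistable abelian schemes}

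\begin{thm}\label{thm:ab}
Let $A$ be a semistable principally polarized abelian scheme over $\M$. Then there is an isomorphism of principally polarized abelian varieties
\[
A_K\cong J_\Lambda\times B,
\]
where $\Lambda$ is as in Definition \ref{def:JL}, and $B$ is isogenous over $K$ to an abelian variety defined over $k$.
\end{thm}

\begin{proof}
\emph{Step 1: the monodromy.} The $\pi_1(\M)$-module $V_\ell A$ is semisimple \cite[3.4.13]{De}. The nonseparating twists act on it unipotently, so $T_a=1+\p_a$. By Corollaries \ref{cor:pi} and \ref{cor:mon} and Lemma \ref{lem:rep},
\[
V_\ell A=(V_\ell J\otimes U)\oplus V_0,\qquad U=\Hom_{\pi_1(\M)}(V_\ell J,V_\ell A),
\]
where the action on $V_0$ is trivial.

\emph{Step 2: the group $\Lambda=\Hom_K(J,A)$ satisfies $\Lambda\otimes\Q_\ell=U$.} Descend $A$ to a finitely generated subfield $k_0\subset k$, and let $K_0=k_0(\M)$. By the theorem of Zarhin and Mori (see \cite{Za}), rational Tate modules over $K_0$ are semisimple, and their Galois homomorphisms are spanned by those of the abelian varieties. So $U$ is a semisimple $\operatorname{Gal}(K_0)$-module, and it suffices to make it trivial. The action factors through $\operatorname{Gal}(k_0)$. Enlarging $k_0$, we may assume that it is trivial modulo $\ell^2$ on a lattice in $U$.

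Spread out $J$ and $A$ over a normal variety over a finite field, with function field $K_0$, so that all fibers of $J$ are ordinary. Let $u$ be an eigenvalue on $U$ of the Frobenius element of a closed point. For every eigenvalue $\alpha$ of this element on $V_\ell J$, the product $u\alpha$ is an eigenvalue on $V_\ell A$. Hence $u$ is algebraic, and all its complex absolute values equal $1$. At each finite place some $\alpha$ is a unit, since the fiber is ordinary. So $u$ is an algebraic integer, and thus a root of unity. The congruence modulo $\ell^2$ gives $u=1$. By Chebotarev's theorem and semisimplicity, $U$ is trivial.

\emph{Step 3: the splitting.} The evaluation map $J\otimes\Lambda\to A_K$ is an isogeny onto an abelian subvariety $A_1$. Let $B$ be the orthogonal complement of $A_1$. Then $V_\ell B=V_0$, so all $\ell$-power torsion points of $B$ are $K$-rational. By the Lang--N\'eron theorem, $B$ is isogenous to its $K/k$-trace.

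It follows that the composition factors of any finite subgroup scheme of $B$ have prime order. Those of a finite subgroup scheme of $A_1$ are composition factors of the torsion of $J$, so they do not. Hence $A_1\cap B=0$ as a scheme, and $A_K=A_1\times B$ as polarized varieties.

\emph{Step 4: the kernel $G$ of $J\otimes\Lambda\to A_1$ is connected.} The Galois stable sublattices of $T_p\otimes\Z^r$ come from sublattices of $\Z_p^r$. So by Cartier duality there is a basis of $\Lambda$ in which the identity component of $G$ is $G^0=\prod\ker\phi^{a_i}$. Put $J'=(J\otimes\Lambda)/G^0=\prod J^{(p^{a_i})}$.

Suppose that the \'etale subgroup $G/G^0\subset J'$ is nonzero, and let $G'$ be a simple subgroup of it. Identify $J'(\bar K)$ with $J(\bar K)\otimes\Lambda$. By absolute irreducibility,
\[
G'(\bar K)=J[q](\bar K)\otimes v
\]
for some prime $q$ and some $v=(v_i)\in\Lambda\setminus q\Lambda$. Consider $v'=(v_i\phi^{a_i})\colon J\to J'$.

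We claim that $v'(J[q])$ is \'etale. This is clear for $q\ne p$. Let $q=p$. If $a_i=0$ and $p\nmid v_i$, then the $i$th projection embeds $G'$ in $J[p]$, contrary to Lemma \ref{lem:split}. Hence $v'$ kills $\ker\phi$, which proves the claim.

Thus $v'(J[q])=G'$. So the homomorphism $v\colon J\to A_K$ kills $J[q]$, that is, $v\in q\Lambda$. This is a contradiction.

\emph{Step 5: the polarization.} Since $\End_KJ=\Z$, the pullback of the polarization to $J\otimes\Lambda$ is given by a positive definite integral form on $\Lambda$. Comparing degrees, we get $(\det\Lambda)^g=|G|$, which is a power of $p$. The identity component of the kernel of this polarization contains $G$ and has the same order. Hence $A_1=J_\Lambda$.
\end{proof}

\section{Degenerations of families of curves}\label{sec:deg}

This section is devoted to the following result.

\begin{thm}\label{thm:ss}
Every smooth family $Y\to\M$ of curves of genus $h\le\beta(g)$ is semistable.
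\end{thm}

We must show that the nonseparating twists act unipotently on $V$, the first $\ell$-adic cohomology of a fiber. For $h\le g$ this follows from Korkmaz's theorem \cite[Theorems 1 and 2]{Ko}: a complex representation of $\Gamma$ of dimension at most $2g$ is trivial or the standard symplectic one. So we assume below that $g\ge4$ and $h\ge2$.

\subsection{Test curves}\label{ss:test}
Let $\gamma\ge3$. The rational Picard group of $\Mb_{\gamma,r}$ is spanned by the Hodge class $\lambda$, the cotangent classes $\psi_j$, and the boundary classes \cite{Mw}. As in \cite{GKM}, we put $\delta_{0,\{j\}}=-\psi_j$ and write a class as
\[
a\lambda-b_0\delta_0-\sum b_{i,I}\delta_{i,I},\qquad\text{with } b_1=b_{1,\varnothing}.
\]
By \cite[Theorem 2.1]{GKM}, each of the numbers
\begin{equation}\label{eq:F}
b_0,\qquad a-12b_0+b_1,\qquad 2b_0-b_{i,I}\ \ (1\le i\le\gamma-1),\qquad b_{i,I}
\end{equation}
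is the degree of this class on a certain morphism $\PP^1\to\Mb_{\gamma,r}$. All the $b_{i,I}$ occur, since $\delta_{i,I}=\delta_{\gamma-i,I^c}$ and $\gamma\ge3$.

We need three of these curves explicitly. In each of them the marked points lie on the fixed smooth component.
\begin{itemize}
\item[$R_0$:] A varying four-pointed rational curve is attached at its four points to a fixed curve of genus $\gamma-3$. The degree is $b_0$. All nodes of all members are nonseparating.
\item[$R_1$:] A pencil of stable plane cubics is attached at a base point to a fixed curve of genus $\gamma-1$. The degree is $a-12b_0+b_1$.
\item[$R_2$:] Two points of a varying four-pointed rational curve are identified, and the other two are attached to a fixed curve of genus $\gamma-2$. The degree is $2b_0-b_1$. A general member has only nonseparating nodes, and one member lies in $\Delta_1$.
\end{itemize}
For a nef class the numbers \eqref{eq:F} are non-negative. Hence
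\begin{equation}\label{eq:nef}
a=0\ \Longrightarrow\ b_0=0\ \Longrightarrow\ b_{i,I}=0\ \text{ for }1\le i\le\gamma-1 .
\end{equation}

\subsection{The nodes of the degenerate fibers}
Take $N$ as in Corollary \ref{cor:mon} for $\Jac Y$, and let $\MN$ be as in Notation \ref{not:root}. By \cite[Theorem 2.4]{DM}, $Y$ has stable reduction at the generic points of the boundary of $\MN$. By the theorem of de Jong and Oort \cite{dJO}, it then extends to a stable curve over the whole of $\MN$, again denoted by $Y$.

Let $z\in\MN(k)$ lie over a curve with nodes $\nu$. Each node of $Y_z$ has a local equation $uv=\prod_\nu s_\nu^{w_\nu}$. We say that it \emph{belongs to} $\nu$ if $w_\nu>0$. Every node of $Y_z$ belongs to some $\nu$, and the number of nodes belonging to $\nu$ depends only on the type of $\nu$. We let $d$ be this number for nonseparating $\nu$.

The specialization map identifies $H^1(Y_z,\Q_\ell)$ with the subspace of $V$ fixed by all the $T_\nu^N$ \cite[IX]{SGA7}. On this subspace $T_\nu$ acts as a generator of the group $\mu(\nu)$, which acts on $Y_z$. Since the $T_\nu^N$ are unipotent,
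\begin{equation}\label{eq:eigen}
\text{every common eigenvector of the $T_\nu$ lies in } H^1(Y_z,\overline\Q_\ell).
\end{equation}

Given a clutching morphism $Z\to\Mb$, put $\widetilde Z=(Z\times_{\Mb}\MN)_{\rm red}$. We use two such morphisms. For $Z=\Mb_{g-1,n+2}$, the last two marked points are glued into a node $y$. For $Z'=\Mb_{g-1,1}$, a fixed smooth curve of genus one carrying all $n$ marked points is attached. Put
\[
\varrho=2^{g-2}(2^{g-1}-1).
\]

\begin{lem}\label{lem:small}
Every finite \'etale cover of $\widetilde Z$ of degree less than $\varrho$ is trivial. Every finite quotient of $\pi_1(\widetilde Z')$ of order less than $|\Sp_{2g-2}(\F_2)|$ is trivial.
\end{lem}

\begin{proof}
Both stacks lift to smooth proper stacks over $W(k)$, so it suffices to treat them over $\mathbb C$. Over the interior of $Z$ or $Z'$ they are the gerbes of $N$th roots of the product of the two cotangent lines at the new node. The moduli stack of curves with a nonzero tangent vector at each marked point maps onto this gerbe, smoothly and with connected fibers.

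Hence both fundamental groups are quotients of the profinite completion of the mapping class group of a compact surface of genus $g-1\ge3$ with boundary. Such a group has no proper subgroup of index less than $\varrho$, by Berrick, Gebhardt, and Paris \cite{BGP}. It has no nontrivial quotient smaller than $\Sp_{2g-2}(\F_2)$, by Kielak and Pierro \cite{KP}.
\end{proof}

\subsection{The case $d>0$}
The nodes belonging to $y$ form a finite \'etale cover of $\widetilde Z$ of degree $d$. Their branches form a finite \'etale cover $\mathcal E\to\widetilde Z$ of degree $2d$. Let $L$ be the line bundle on $\mathcal E$ of cotangent lines to the branches, and $L'$ that of the opposite branches. Both are pullbacks of $\psi$-classes, hence they are nef \cite[Theorem 0.4]{Ke}.

\begin{lem}\label{lem:nodes}
\textup{(a)} $L$ has degree zero on every curve lying over $R_0\to Z$.

\textup{(b)} If two nodes $x,y$ together do not disconnect a stable curve, then no node of $Y$ belongs to both of them.

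\textup{(c)} The cover $\mathcal E\to\widetilde Z$ is trivial.
\end{lem}

\begin{proof}
The product of the cotangent lines at a node is the pullback of the conormal bundle of the corresponding boundary branch of $\Mb_h$. The equation of this branch pulls back to $\prod s_\nu^{w_\nu}$. Therefore
\[
c_1(L)+c_1(L')=\frac{w_y}{N}(\psi_{n+1}+\psi_{n+2})-D,
\]
where $w_y$ is locally constant on $\mathcal E$, and $D$ is the effective divisor with local equation $\prod_{\nu\ne y}s_\nu^{w_\nu}$. This divisor lies over the boundary of $Z$.

The pushforward of this class to $Z$ is nef and has $a=0$. By \eqref{eq:nef} it has $b_0=0$. So its degree on $R_0$ is zero, and (a) follows from the nefness of $L$ and $L'$. The equality $b_0=0$ also means that $D$ has no component over $\Delta_0\subset Z$. This is (b).

Consider a stable curve with rational components whose dual graph is the prism over a $(g-1)$-gon. It has $3g-3$ nodes, and no two of them disconnect it. The corresponding fiber of $Y$ has at most $3h-3$ nodes. So by (b),
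\[
d\le\frac{h-1}{g-1}<\varrho .
\]
Now (c) follows from Lemma \ref{lem:small}, applied first to the nodes and then to the two branches of each node.
\end{proof}

\begin{lem}\label{lem:weight}
Let $x$ be a nonseparating node of a curve parametrized by $Z$. Then $\mu(x)$ acts trivially on the fibers of $L$ over the corresponding point of $\widetilde Z$.
\end{lem}

\begin{proof}
Restrict $L$ to a component of $\mathcal E$, which we identify with $\widetilde Z$. The group $\mu(x)$ acts on the fiber of $L$ as it acts on $s_x^j$, and $\mu(y)$ acts as it does on $s_y^{j'}$, for some integers $j,j'$. Modulo $N$ these integers depend neither on the point nor on $x$, because the stack of pointed curves with a chosen nonseparating node is connected.

Let $\widetilde\Delta_0\subset\widetilde Z$ be the reduced preimage of $\Delta_0\subset Z$; its class is $\delta_0/N$. Let $P$ be the line bundle on $\widetilde Z$ locally generated by $s_y$; its class is $(\psi_{n+1}+\psi_{n+2})/N$. Over $R_0$ all the groups $\mu(\nu)$ act trivially on $L(j\widetilde\Delta_0)\otimes P^{-j'}$. Hence this bundle descends to $R_0=\PP^1$, and its degree there is an integer. By Lemma \ref{lem:nodes}(a) the degree equals $-j/N$. So $N$ divides $j$.
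\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ss} for $d>0$]
Let $z\in\MN(k)$ lie over an irreducible curve with exactly two nodes $x$ and $y$. The preceding lemmas apply with either node in the role of $y$. By Lemma \ref{lem:nodes}(c), $\mu(x)\times\mu(y)$ fixes all nodes of $Y_z$ and their branches. Since $d>0$, every component of $Y_z$ passes through a node. So this group acts trivially on the dual graph.

Let $W$ be a component of the normalization of $Y_z$ containing a branch of a node that belongs to $y$. By Lemma \ref{lem:weight}, $\mu(x)$ fixes a point of $W$ and acts trivially on its cotangent line. As $p\nmid N$, it acts trivially on $W$. By symmetry, on every component one of the groups $\mu(x)$, $\mu(y)$ acts trivially.

By \eqref{eq:eigen}, $T_x$ and $T_y$ have no common eigenvector with both eigenvalues different from $1$. In other words, $T_y$ is unipotent on
\[
V'=(T_x-1)^{2h}V .
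\]
The mapping class group of the surface cut along $x$ acts on $V'$. Its nonseparating twists are conjugate to $T_y$, so they act as $1+\p_a$. By \eqref{eq:nil} and Lemma \ref{lem:rep}, each composition factor of $V'$ is trivial or is the homology of a closed surface of genus $g-1$. The boundary twist $T_x$ acts trivially on such factors. But $T_x-1$ is invertible on $V'$. Hence $V'=0$.
\end{proof}

\subsection{The case $d=0$}
The next lemma is a form of Szpiro's rigidity theorem \cite{Sz}; we recall the argument.

\begin{lem}\label{lem:prod}
A smooth family of curves of genus $h\ge2$ over a product $B_1\times B_2$ of smooth connected projective curves is isotrivial on the fibers of one of the two projections.
\end{lem}

\begin{proof}
Replacing the $B_i$ by finite \'etale covers, we may assume that the family is given by a morphism to a fine moduli scheme $M$ of curves with level structure. Suppose that its restriction $S\to B_1\times\{b\}$ is not isotrivial. Then $\omega=\omega_{S/B_1}$ is ample \cite{Sz}.

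For a power $q$ of $p$, the kernel of the Frobenius map $H^1(S,\omega^{-q})\to H^1(S,\omega^{-pq})$ is a subquotient of $H^0(S,\Omega^1_S\otimes\omega^{-pq})$. The latter group vanishes, as one sees by restricting to the fibers. Since $H^1(S,\omega^{-q})=0$ for large $q$, we obtain $H^1(S,\omega^{-1})=0$. This is the tangent space of the scheme $\Hom(B_1,M)$ at the point defined by $S$. So this point is isolated, and the map $B_2\to\Hom(B_1,M)$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ss} for $d=0$]
In this case $Y$ is smooth over all curves without separating nodes. An ample class on the coarse space of $\Mb_h$ pulls back to a nef rational class $\Xi$ on $\Mb$, which we write as in Section \ref{ss:test}. Its degree on a curve vanishes exactly when the fibers of $Y$ over this curve are all isomorphic.

Take two independently varying four-pointed rational curves. Attach them to each other at three points, and attach each by its fourth point to a fixed smooth $n$-pointed curve of genus $g-3$. This gives a morphism $\PP^1\times\PP^1\to\Mb$ whose members have no separating nodes. Both rulings are numerically equivalent to $R_0$.

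Pass to covers of the two factors on which the pullbacks of the boundary points and of the cotangent lines are divisible by $N$. The morphism then lifts to $\MN$, and Lemma \ref{lem:prod} gives $b_0=0$. By \eqref{eq:nef}, $b_{i,I}=0$ for $1\le i\le g-1$.

In particular $\Xi\cdot R_2=0$. The general fiber of $Y$ over $R_2$ is smooth, hence all of them are. So no node of $Y$ belongs to a node of type $\Delta_1$. We may therefore apply Lemma \ref{lem:prod} in the same way to two pencils of cubics attached to a fixed curve of genus $g-2$. This gives $\Xi\cdot R_1=0$, that is, $a=0$.

The remaining classes $\delta_{0,I}$ restrict trivially to $Z'$. Hence all fibers of $Y$ over $\widetilde Z'$ are isomorphic to one smooth curve $Y_0$, and this family is given by a homomorphism $\pi_1(\widetilde Z')\to\Aut Y_0$.

By Stichtenoth's theorem \cite{St}, $|\Aut Y_0|<16h^4$ unless $Y_0$ is a Hermitian curve. In the latter case $h=q(q-1)/2$ and $|\Aut Y_0|=q^3(q^3+1)(q^2-1)$, with $q\ge3$. In both cases
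\[
|\Aut Y_0|\le75\,h^4\le75\,\beta(g)^4<|\Sp_{2g-2}(\F_2)| .
\]
For $g=4$ and $g=5$ the last inequality is checked against the orders $1\,451\,520$ and $47\,377\,612\,800$. For $\gamma=g-1\ge5$ it follows from $\beta(g)<\gamma\,2^{2\gamma-1}$ and $|\Sp_{2\gamma}(\F_2)|>2^{2\gamma^2+\gamma-1}$.

By Lemma \ref{lem:small} the family over $\widetilde Z'$ is constant. Take a point $z$ of $\widetilde Z'$ with a nonseparating node $x$. Then $\mu(x)$ acts trivially on $Y_z$, and by \eqref{eq:eigen} the twist $T_x$ is unipotent.
\end{proof}

\section{The morphisms $\M_{g,n}\to\M_{h,m}$}\label{sec:end}

\subsection{Morphisms with trivial monodromy}

\begin{lem}\label{lem:const}
Let $F\colon\M\to\M_{h,m}$ be given by a family $(Y;y_1,\dots,y_m)$. If $\pi_1(\M)$ acts trivially on $V_\ell\Jac Y$, then $F$ is constant.
\end{lem}

\begin{proof}
Consider the outer action of $\pi_1(\M)$ on the pro-$\ell$ fundamental group of a punctured fiber. It is unipotent on the abelianization, so its image is a pro-$\ell$ group. Since $\Gamma$ is perfect \cite[\S5.1]{FMa}, this image is trivial by Corollary \ref{cor:pi}.

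By the Oda--Tamagawa criterion, the pointed curve has good reduction at the generic points of the boundary. By Moret-Bailly's purity theorem, $F$ then extends to a morphism $\Mb\to\M_{h,m}$; see \cite[2.11(c),(d)]{Sx} for both results. Every morphism $\PP^1\to\M_{h,m}$ is constant \cite[\S4]{Sx}. So all the numbers \eqref{eq:F} vanish for the pullback of an ample class. This pullback is therefore zero, and $F$ is constant.
\end{proof}

\subsection{Curves with a free automorphism}
An ordinary curve of genus $2$ has connected cyclic \'etale covers of every degree. So there is a curve $X_0$ of genus $g$ over $k$ with an automorphism $\sigma$ which generates a freely acting group of order $g-1$. We use it twice.

\begin{lem}\label{lem:rank}
Let $g\ge4$. If $J_\Lambda$ is the Jacobian of a smooth family $Y\to\M$, then the rank $r$ of $\Lambda$ is at most $1$.
\end{lem}

\begin{proof}
Let $Y_0$ be the fiber of $Y$ over $X_0$, with any choice of marked points. Since $J_\Lambda$ comes from $\M_g$, the automorphism $\sigma$ acts on the polarized variety $\Jac Y_0$, and $V_\ell\Jac Y_0\cong(V_\ell\Jac X_0)^r$ equivariantly. Assume that $r\ge1$. By the precise form of Torelli's theorem \cite{Se}, one of $\pm\sigma$ is induced by an automorphism $\tau$ of $Y_0$.

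The automorphism $\sigma^2$ has no fixed point on $X_0$, so its trace on $H^1(X_0)$ is $2$. Hence the trace of $\tau^2$ on $H^1(Y_0)$ is $2r$. In particular $\tau^2\ne1$, and its Lefschetz number $2-2r$ is non-negative.
\end{proof}

Let $\mathcal C\to\M$ be the universal curve, with sections $x_1,\dots,x_n$. For $a=0$ the following lemma is contained in \cite{Wa}.

\begin{lem}\label{lem:sect}
The only sections of $\mathcal C^{(p^a)}\to\M$ are the $x_i^{(p^a)}$.
\end{lem}

\begin{proof}
Let $X$ be the geometric generic curve of genus $g$. A non-constant morphism $X\to X^{(p^a)}$ is purely inseparable, because the genera agree. So it is a power of the relative Frobenius followed by an isomorphism $X^{(p^b)}\cong X^{(p^a)}$. The moduli point of $X$ is not algebraic over $\F_p$, and $\Aut X$ is trivial. Hence $b=a$, and our morphism is the relative Frobenius itself.

A section $y$ restricts to a morphism from the space of ordered configurations of $n$ points of $X$ to $X^{(p^a)}$. If this morphism depends on the $i$th point, then $y=x_i^{(p^a)}$ by the preceding paragraph.

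Otherwise the two pullbacks of $y$ to $\M\times_{\M_g}\M$ agree generically, hence everywhere. The value of $y$ at $X_0$ then does not depend on the marked points, so it is fixed by $\sigma^{(p^a)}$. This is impossible.
\end{proof}

\subsection{Proof of Theorems \ref{thm:1} and \ref{thm:2}}
Let $F$ be a non-constant morphism as in either theorem, given by a family $(Y;y_1,\dots,y_m)$. It is semistable, by Theorem \ref{thm:ss} in the first case and by assumption in the second. By Theorem \ref{thm:ab},
\[
\Jac Y_K\cong J_\Lambda\times B .
\]
By Lemma \ref{lem:const}, $\Lambda\ne0$. The Jacobian of a smooth curve is indecomposable as a principally polarized variety, so $B=0$. The lattice $\Lambda$ has rank one: this follows from Lemma \ref{lem:rank} if $g\ge4$, and from the inequality $h\le3$ if $g=3$.

Thus $h=g$, and $\Jac Y_K\cong\Jac C^{(p^a)}$ as polarized varieties for some $a\ge0$. By Torelli's theorem over $K$ \cite{Se}, $Y_K\cong C^{(p^a)}$. The isomorphisms between the two families form a finite unramified scheme over the normal stack $\M$. Hence $Y\cong\mathcal C^{(p^a)}$ over the whole of $\M$.

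By Lemma \ref{lem:sect}, $y_j=x_{\iota(j)}^{(p^a)}$ for some map $\iota$. This map is injective, because the sections $y_j$ are disjoint. So $F=\Fr^a\circ\,\pi_\iota$. \qed

\end{document}
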